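\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\Ex}{\mathbb E}
\newcommand{\se}{\mathsf e}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sd}{\mathsf d}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\numberwithin{equation}{section}

\title[Density coefficients without Ahlfors regularity]{Characterization of bounded Riesz transforms and removable sets in terms of density coefficients}
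\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $0<n<d$ be integers, let $\mu$ be a finite Radon measure in $\R^d$, and put $\theta_\mu(x,r)=r^{-n}\mu(B(x,r))$. We show that
\[
\iint_0^\infty|\theta_\mu(x,r)-\theta_\mu(x,2r)|^2\,\frac{dr}r\,d\mu(x)\approx
\int\Big(\sup_{r>0}\theta_\mu(x,r)^2+\int_0^\infty\beta_{\mu}(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\Big)d\mu(x),
\]
where $\beta_\mu$ is the $L^2$ coefficient of Jones, David, and Semmes. No Ahlfors regularity, growth, or density condition is assumed. As a consequence, a Carleson condition on the masses of balls characterizes the $L^2(\mu)$ boundedness of the codimension one Riesz transform, and that of all odd singular integrals in any codimension. Also, a compact subset of $\R^{n+1}$ is removable for Lipschitz harmonic functions if and only if it supports no non-zero measure for which the left-hand side above is finite. The proof rests on an exact identity for the heat flow of $\mu$.
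\end{abstract}

\maketitle

\section{Introduction}

Much of quantitative rectifiability grew out of the Painlev\'e problem, which asks for a description of the sets that are removable for bounded analytic functions or for Lipschitz harmonic functions. Its standard tools are the $\beta$ coefficients, which compare a set with planes. A recurring question is whether the same information can be recovered from \emph{radial} coefficients, which record only what is seen on spheres or in balls centered on the set.

One example is Carleson's $\ve$ coefficient, whose square function detects rectifiability \cite{JTV,FTV}. For Ahlfors regular boundaries, a Carleson condition on $\ve$ characterizes the two-sided corkscrew property \cite{CTV}, and Tolsa and Wang \cite{TW} have shown that power decay of $\ve$ characterizes $C^{1,\alpha}$ domains (see also \cite{CET}). However, $\ve$ needs two complementary sets, and the Painlev\'e problem calls for quantitative estimates on measures which are far from Ahlfors regular. Here we obtain such estimates for the radial coefficient that makes sense for every measure and in every codimension.

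Fix integers $0<n<d$. For a Radon measure $\mu$ in $\R^d$, let
\[
\theta_\mu(x,r)=\frac{\mu(B(x,r))}{r^n},\qquad \Delta_\mu(x,r)=\theta_\mu(x,r)-\theta_\mu(x,2r),\qquad
\DD(\mu)=\iint_0^\infty\Delta_\mu(x,r)^2\,\frac{dr}r\,d\mu(x).
\]
We say that $\mu$ has $n$-growth if $\theta_\mu$ is bounded. Chousionis, Garnett, Le, and Tolsa \cite{CGLT} proved the following quantitative relative of Preiss' theorem.

\begin{theoremA}
An $n$-Ahlfors regular measure $\mu$ is uniformly $n$-rectifiable if and only if $\int_B\int_0^{r(B)}\Delta_\mu^2\,\frac{dr}r\,d\mu\le C\,r(B)^n$ for all balls $B$ centered on $\supp\mu$.
\end{theoremA}

See \cite{TT,Le} for variants under two-sided density bounds. Beyond the Ahlfors regular case, the main quantitative result is the following theorem from Tolsa's memoir \cite{To1}.

\begin{theoremB}
Let $n=1$ and let $\mu$ be a finite measure in the plane with $1$-growth. The Cauchy transform is bounded in $L^2(\mu)$ if and only if $\DD(\mu|_Q)\le C\mu(Q)$ for all squares $Q$.
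\end{theoremB}

Its proof builds auxiliary measures on approximating curves, and this construction is singled out in \cite{To1} as the main obstacle when $n>1$.

For the $\beta$ coefficients the theory is available in all dimensions. Put
\[
\beta_\mu(x,r)^2=\inf_L\frac1{r^{n+2}}\int_{B(x,r)}\dist(z,L)^2\,d\mu(z),\qquad
J_\mu(x)=\int_0^\infty\beta_\mu(x,r)^2\theta_\mu(x,r)\,\frac{dr}r,
\]
where $L$ runs over the affine $n$-planes. Let $\JJ(\mu)=\int J_\mu\,d\mu$ and $M_\mu(x)=\sup_{r>0}\theta_\mu(x,r)$. The function $U_\mu=M_\mu+J_\mu^{1/2}$ is the Jones--Wolff potential.

By an \emph{odd singular integral} we mean a convolution operator $T$ with an odd kernel $\mathsf k$ such that $|\nabla^j\mathsf k(x)|\le C_j|x|^{-n-j}$ for all $j\geq0$. It is bounded in $L^2(\mu)$ if its truncations $T_t$ are uniformly bounded. The Riesz transform has kernel $x/|x|^{n+1}$. The Lipschitz harmonic capacity $\kappa(\Sigma)$ of a compact set $\Sigma\subset\R^{n+1}$ is the supremum of $|\langle\Delta f,1\rangle|$ over the $1$-Lipschitz functions $f$ which are harmonic off $\Sigma$. It vanishes exactly when $\Sigma$ is removable for Lipschitz harmonic functions. The three parts of the next theorem are due to Girela-Sarri\'on \cite{Gi}, to Jaye, Nazarov, and Tolsa \cite{JNT}, and to D\k{a}browski and Tolsa \cite{DT}, respectively.

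\begin{theoremC}
\textup{(i)} If $\mu$ is finite and $\theta_\mu\le\theta_0$, every odd singular integral satisfies $\sup_t\|T_t\mu\|_{L^2(\mu)}^2\le C_T(\JJ(\mu)+\theta_0^2\|\mu\|)$.

\textup{(ii)} If $\mu$ has no atoms and all odd singular integrals are bounded in $L^2(\mu)$, then $\mu$ has $n$-growth and $\JJ(\mu|_Q)\le C\mu(Q)$ for all cubes $Q$.

\textup{(iii)} If $d=n+1$, the Riesz transform alone suffices in \textup{(ii)}. Moreover, $\kappa(\Sigma)$ is comparable to the supremum of $\|\mu\|$ over the measures on $\Sigma$ with $U_\mu\le1$ on $\supp\mu$.
\end{theoremC}

Our main result says that the masses of balls determine the Jones--Wolff energy up to constants, for all $n$ and $d$ and with no hypothesis on the measure.

\begin{theorem}\label{teomain}
Let $0<n<d$ be integers. For every finite Radon measure $\mu$ in $\R^d$,
\begin{equation}\label{eqmain}
C^{-1}\int U_\mu^2\,d\mu\le\DD(\mu)\le C\int U_\mu^2\,d\mu,
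\end{equation}
where $C$ depends only on $d$.
\end{theorem}

Together with Theorem C, this extends Theorem B to all dimensions and codimensions.

\begin{theorem}\label{teosio}
For a Radon measure $\mu$ in $\R^d$ without atoms, the following are equivalent.
\begin{itemize}
\item[(a)] There is $C$ such that $\DD(\mu|_Q)\le C\mu(Q)$ for all cubes $Q$.
\item[(b)] All odd singular integrals are bounded in $L^2(\mu)$.
\end{itemize}
If $d=n+1$, they are also equivalent to the $L^2(\mu)$ boundedness of the Riesz transform.
\end{theorem}

It also gives an answer to the Painlev\'e problem for Lipschitz harmonic functions in the form of a classical energy criterion, in which no planes or angles appear.

\begin{coro}\label{corocap}
For every non-empty compact set $\Sigma\subset\R^{n+1}$,
\[
\kappa(\Sigma)\approx\sup\big\{\DD(\mu)^{-1/2}:\ \mu\text{ is a probability measure on }\Sigma\big\}.
\]
Thus $\Sigma$ is removable if and only if it supports no non-zero measure with $\DD(\mu)<\infty$.
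\end{coro}

When $n$ is replaced by a non-integer exponent, $\DD(\mu)$ is comparable to the Wolff energy, by a theorem of Chousionis, Prat, and Tolsa \cite{CPT}. Theorem \ref{teomain} treats the remaining exponents in $(0,d)$, for which there is cancellation. We do not address whether the Riesz transform alone implies (a) in higher codimension; for Ahlfors regular measures, see \cite{Op}.

The difficult inequality in \eqref{eqmain} is the first one, and it has no single-scale version. On the unit sphere of $\R^3$, for instance, $\Delta_\mu$ vanishes for $r\le1$ while $\beta_\mu$ does not. On a graph of small slope, $\Delta_\mu$ is of second order in the height. So the Littlewood--Paley argument of \cite[Section 4]{TW}, which recovers the height from a radial coefficient up to an error that can be absorbed, recovers here only the density.

The height is recovered from an identity, Theorem \ref{teoid}, which plays the part that the Melnikov--Verdera identity \cite{MV} plays in the plane. It says that a non-negative quantity $\Psi$, which measures how unevenly $\mu$ is distributed, integrates to exactly $4$ times a Gaussian $\beta^2$, plus a boundary term. Our Main Lemma says that, up to errors controlled by $\Delta_\mu$ or small enough to be absorbed, the integral of $\Psi$ is at most $\frac72+\frac13$ times that of the Gaussian $\beta^2$. The theorem comes from the gap between these two constants.

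Several ideas are borrowed. Gaussian moments of measures go back to Preiss \cite{Pr}, and our covariance matrix is the one in Eldan's stochastic localization \cite{El}. The identity is a cubic analogue of the entropy formula of Perelman and Ni \cite{Ni}. Blowing up only at places which dominate their neighbors is the strategy of \cite{JNT}, and uniform measures arise as limits as in \cite{CGLT}. The use of the distance $W_2$ to measure flatness comes from \cite{To3}.

The paper is organized in the following way. Section \ref{secprelim} collects notation and known results. We prove the identity in Section \ref{secid}, and we linearize around flat measures in Section \ref{secflat}. In Section \ref{secdiff} we state the Main Lemma and deduce the first inequality in \eqref{eqmain}. The Main Lemma is proved in Section \ref{secML}, the second inequality in Section \ref{secconv}, and the two applications in Section \ref{secapp}.

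\subsection*{AI disclosure} This manuscript, including its proofs, was produced by an AI system.

\section{Preliminaries}\label{secprelim}

Unless we say otherwise, the constants implicit in $\lesssim$ and $\approx$ depend only on $d$. We put $k=d-n$ and write $y=(y',y'')\in\R^n\times\R^k$. Balls are open, planes are affine and $n$-dimensional, and projections are orthogonal and of rank $n$. Matrices carry the Hilbert--Schmidt norm, and $A(v,v)=Av\cdot v$. Any two projections satisfy $|\Pi-\widetilde\Pi|=\sqrt2\,|\Pi^\perp\widetilde\Pi|$, where $\Pi^\perp=I-\Pi$. We denote by $P_t$ the convolution with the Gaussian of covariance $tI$. The subscript $\mu$ is often omitted.

\subsection{Uniform measures}
A measure is \emph{flat} if it equals $c\HH^n|_L$ for some plane $L$ and $c>0$. A non-zero measure $\nu$ is \emph{uniform} if $\theta_\nu$ is constant on $\supp\nu\times(0,\infty)$. We use three known facts.
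\begin{itemize}
\item[(U1)] If $\nu(B(x,r))$ does not depend on $x\in\supp\nu$, then for some integer $l$ the ratio $r^{-l}\nu(B(x,r))$ has a positive finite limit as $r\to0$ \cite[Theorem 1.4]{KP}.
\item[(U2)] A uniform measure $\nu$ is uniformly rectifiable \cite{To2}. Hence, by \cite{DS}, we have $\int_B\int_0^{r(B)}\beta_\nu^2\,\frac{dr}r\,d\nu\le C_\nu\, r(B)^n$ for all balls $B$.
\item[(U3)] If $\nu$ is uniform and not flat, then $\liminf_{r\to\infty}\beta_\nu(x,r)>0$ for all $x$. This restates Preiss' theorems that $\nu$ has a unique tangent measure at infinity, and is flat if that tangent is flat \cite[Section 3]{Pr}.
\end{itemize}

\begin{lemma}[compare \cite{CGLT}]\label{lemunif}
If $\nu\ne0$ and $\Delta_\nu=0$ on $\supp\nu\times(0,\infty)$, then $\nu$ is uniform.
\end{lemma}

\begin{proof}
For $x,z\in\supp\nu$, $r<s$, and $j$ large,
\[
\nu(B(x,r))=2^{-jn}\nu(B(x,2^jr))\le2^{-jn}\nu(B(z,2^js))=\nu(B(z,s)).
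\]
Letting $r\uparrow s$, we see that (U1) applies. Since $\theta_\nu(x,r)=\theta_\nu(x,2^{-j}r)$ for all $j$, we get that $l=n$ and that $\theta_\nu$ is constant.
\end{proof}

\subsection{The maximal density}
We need the following case of the mass bound of Edelen, Naber, and Valtorta \cite[Section 2.2]{ENV}. Let $\nu$ be concentrated on a ball of radius $r$, and let $\lambda>0$. If
\[
\liminf_{s\to0}\theta_\nu(x,s)\le\lambda\quad\text{and}\quad\int_0^{2r}\beta_\nu(x,s)^2\,\one_{\{\theta_\nu(x,s)>\lambda\}}\frac{ds}s\le\lambda\quad\text{for $\nu$-a.e.\ }x,
\]
then $\|\nu\|\le C_1\lambda r^n$, with $C_1=C_1(d)$.

\begin{lemma}\label{lemmax}
For $\mu$ finite, $\int M_\mu^2\,d\mu\lesssim\JJ(\mu)+\sup_{r>0}\int\theta_\mu(x,r)^2\,d\mu(x)$.
\end{lemma}

\begin{proof}
Let $g(x)=J_\mu(x)^{1/2}+\liminf_{s\to0}\theta_\mu(x,s)$. The mass bound applies to the restriction of $\mu$ to $B\cap\{g\le\lambda\}$, for any ball $B$. So if $\theta_\mu(x,r)>2C_1\lambda$, then half of the mass of $B(x,r)$ lies in $\{g>\lambda\}$. The weak type inequality for the centered maximal operator gives $\mu\{M_\mu>2C_1\lambda\}\lesssim\mu\{g>\lambda\}$. Integrate against $\lambda\,d\lambda$ and use Fatou's lemma.
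\end{proof}

\subsection{Gaussian coefficients}
Let $\mu\neq0$ have at most polynomial growth at infinity. Define
\[
u(y,r)=u_\mu(y,r)=(2\pi r^2)^{-n/2}\int e^{-|z-y|^2/2r^2}\,d\mu(z),\qquad D(y,r)=u(y,r)-u(y,2r).
\]
For $\nu=c\HH^n|_L$ we have $u_\nu=c\,e^{-\dist(y,L)^2/2r^2}$. In general,
\begin{align}
u(\cdot,r)&=(r/s)^kP_{r^2-s^2}\,u(\cdot,s)\quad\text{for }s<r,\label{eqsemi}\\
D(x,r)&=(2\pi)^{-n/2}\int_0^\infty\Delta_\mu(x,sr)\,s^{n+1}e^{-s^2/2}\,ds.\label{eqD}
\end{align}

Let $\Ex=\Ex_{y,r}$ be the expectation when $z$ has law proportional to $e^{-|z-y|^2/2r^2}\mu$, and let $\xi=(z-y)/r$. Put
\[
V=\Ex\,\xi=r\nabla\log u,\qquad A=\operatorname{Cov}\xi=I+r^2\nabla^2\log u,\qquad m=1+\Ex|\xi|^2.
\]
If $\lambda_1\ge\dots\ge\lambda_d\ge0$ are the eigenvalues of $A$, we set
\begin{gather*}
b=\sum_{i>n}\lambda_i,\qquad G=\sum_{i\le n}(1-\lambda_i)^2+\sum_{i>n}\lambda_i^2,\qquad\tau=n-\tr A,\\
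\Psi=2G+\tau^2+3A(V,V),\qquad E=b+\Psi.
\end{gather*}
Then $b=\min_Lr^{-2}\,\Ex\dist(z,L)^2$ is a Gaussian version of $\beta^2/\theta$. Also $G=\min_\Pi|A-\Pi|^2$ and $\tau^2\le d\,G$. The excess $E$ vanishes identically for flat measures. Notice that
\begin{equation}\label{eqtriv}
um\lesssim u(y,2r),\qquad E\lesssim m^2,\qquad u^3E\lesssim u(y,2r)^3.
\end{equation}

For $\mu$ finite, we write
\[
\langle F\rangle_r=r^{-k}\int u^3F\,(y,r)\,dy,\qquad X(r)=\int_r^\infty\langle b\rangle_s\frac{ds}s,\qquad Y(r)=\langle1\rangle_r,\qquad Y^*=\sup_rY(r).
\]
By Young's inequality, $Y(r)\approx r^{-2n}\sum_Q\mu(Q)^3$ for any grid of cubes $Q$ of side comparable to $r$. Hence
\begin{equation}\label{eqY}
\langle E+|\tau|\rangle_r\lesssim Y(2r)\approx Y(r)\approx\int\theta(x,r)^2\,d\mu(x)\le\|\mu\|^3r^{-2n}.
\end{equation}
In particular, $X(r)<\infty$. If $|x-y|<r$, then $\beta^2\theta(x,r)\lesssim u^2b(y,r)$. Averaging in $y$ and integrating in $x$, we get
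\begin{equation}\label{eqbetab}
\int\beta^2\theta(x,r)\,d\mu(x)\lesssim\langle b\rangle_r.
\end{equation}

\subsection{Local inequalities}
On $\R^d\times(0,\infty)$ consider the measures
\[
d\sigma=r^{-k}\,dy\,\frac{dr}r,\qquad \se=u^3E\,d\sigma,\qquad\sfb=\beta^2\theta\,d\mu\,\frac{dr}r,\qquad\sd=D^2\,d\mu\,\frac{dr}r.
\]
We have $\|\sfb\|=\JJ(\mu)$, and $\|\sd\|\lesssim\DD(\mu)$ by \eqref{eqD} and Minkowski's inequality. For a measure $\mathsf f$ on $\R^d\times(0,\infty)$, and a weight $\phi(y)=c_\eta e^{-\eta|y|}$ with $\int\phi=1$, put
\[
\KK\mathsf f=\int_{\{s\ge1/4\}}\frac{d\mathsf f(z,s)}{(s+|z|)^{d+1}},\qquad[F]_r=r^{-k}\int\phi(y)\,u^3F(y,r)\,dy.
\]
We will prove inequalities between such quantities for all finite measures. To \emph{integrate} one of them over $r\geq r_0$ means to apply it to the measures $\mu^{y,r}=r^{-n}\mu(y+r\,\cdot)$ and to integrate with respect to $d\sigma(y,r)$ on $\{r\ge r_0\}$. By Fubini,
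\begin{equation}\label{eqint}
\int_{\{r\ge r_0\}}[F]_s(\mu^{y,r})\,d\sigma=\int_{sr_0}^\infty\langle F\rangle_r\frac{dr}r,\qquad
\int_{\{r\ge r_0\}}\KK\mathsf f_{\mu^{y,r}}\,d\sigma\lesssim\mathsf f_\mu(\{r\ge r_0/4\}).
\end{equation}
The second formula holds whenever $\mathsf f_{\mu^{y,r}}$ is $r^{-n}$ times the image of $\mathsf f_\mu$ under $(z,s)\mapsto((z-y)/r,s/r)$. This is the case for $\se$, $\sfb$, and $\sd$.

\section{An identity for the heat flow}\label{secid}

\begin{theorem}\label{teoid}
For every finite measure $\mu\ne0$ and every $r>0$,
\begin{equation}\label{eqid}
\int_r^\infty\langle\Psi\rangle_s\,\frac{ds}s=4X(r)+Y(r)-\frac14\,rY'(r).
\end{equation}
Moreover, $|rY'(r)|\lesssim Y(r)$.
\end{theorem}

\begin{proof}
Let $\Lambda=I-A=-r\nabla V$ and $t=\tr\Lambda=\tau+k$. We write $F\equiv F'$ if $\langle F\rangle_r=\langle F'\rangle_r$. Integration by parts gives $r\operatorname{div}Z+3V\cdot Z\equiv0$ for vector fields $Z$. There are no convergence problems, because all the integrands below are $O(u^3\,\Ex(1+|\xi|)^4)=O(u(y,2r)^3)$. Take $Z=V$, $Z=|V|^2V$, and $Z=\Lambda V-tV$, and note that $\operatorname{div}\Lambda=\nabla t$. We obtain
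\begin{equation}\label{eqibp}
t\equiv3|V|^2,\qquad3|V|^4\equiv t|V|^2+2\Lambda(V,V),\qquad3t|V|^2\equiv t^2-|\Lambda|^2+3\Lambda(V,V).
\end{equation}

Put $\omega=r\partial_r\log u=\Ex|\xi|^2-n=|V|^2-\tau$. Then
\begin{equation}\label{eqY'}
rY'=\langle3\omega-k\rangle_r=-2\langle\tau\rangle_r,
\end{equation}
which gives the last assertion, by \eqref{eqY}. Next, $r\partial_rV=V+r\nabla\omega$. Using $Z=\omega V$, and then the second relation in \eqref{eqibp},
\begin{align*}
r\partial_r\langle|V|^2\rangle_r&=\big\langle(2-k+3\omega)|V|^2+2V\cdot r\nabla\omega\big\rangle_r
=\big\langle(2-k)|V|^2+\omega\,(2t-3|V|^2)\big\rangle_r\\
&=\big\langle(2-4k)|V|^2+4t|V|^2-2\Lambda(V,V)-2t\tau\big\rangle_r.
\end{align*}
Multiply by $3$ and use the other two relations, together with $\Lambda(V,V)=|V|^2-A(V,V)$:
\[
r\partial_r\langle t\rangle_r=\big\langle2t-2t\tau-4|\Lambda|^2+6\Lambda(V,V)\big\rangle_r=\big\langle4t-2t\tau-4|\Lambda|^2-6A(V,V)\big\rangle_r.
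\]
Add $2-k$ times \eqref{eqY'}. Since $k-|\Lambda|^2=2b-G$, we get
\[
r\partial_r\langle2+\tau\rangle_r=\big\langle4(k-|\Lambda|^2)-2\tau^2-6A(V,V)\big\rangle_r=2\langle4b-\Psi\rangle_r.
\]
Finally, $\langle2+\tau\rangle_r=2Y-\frac12rY'$ tends to $0$ as $r\to\infty$, and \eqref{eqid} follows by integration.
\end{proof}

From \eqref{eqid} and \eqref{eqY} we deduce that
\begin{equation}\label{eqeX}
\se(\{r\ge r_0/4\})\lesssim X(r_0)+Y(r_0).
\end{equation}

\section{The approximating flat measures}\label{secflat}

\subsection{Linear estimates}
Let $\mu\ne0$ be finite, and let $N\geq1$ be an exponent to be fixed shortly. Choose $y_*$ which maximizes $\mu(B(y,1))(1+|y|)^{-N}$ up to a factor $2$, and put $K=1+|y_*|$. All our local inequalities are homogeneous of degree $3$ in $\mu$. So we may assume that $\mu(B(y_*,1))=1$, and then we call $\mu$ \emph{normalized}. In that case
\begin{equation}\label{eqnorm}
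\mu(B(y,1))\le2K^{-N}(1+|y|)^N\quad\text{for all }y\in\R^d.
\end{equation}
We denote $\delta^2=\KK\se$. We write $F=O^*(a)$ if
\[
|F(y)|\le CK^p\,(1+|y|/K)^C\,a,
\]
where $p$ depends only on $d$. The constant $C$ may also depend on $N$, on the number of derivatives taken, and on an upper bound for $r$. Such bounds are preserved by Gaussian convolution and by multiplication by powers of $|y|$ with exponent depending only on $d$.

\begin{lemma}\label{lemlin}
If $\mu$ is normalized, there is a flat measure $\nu=c\HH^n|_L$, with $c\approx_N1$ and $\dist(y_*,L)\lesssim_N1$, such that for $r\ge1$ and $i\ge0$:
\begin{itemize}
\item[(a)] $\int_{B(y,1)}\dist(z,L)^2\,d\mu(z)=O^*(\delta^2)$;
\item[(b)] $\nabla^i(u-u_\nu)(y,r)=O^*(\delta)$;
\item[(c)] $u^3E(y,r)=O^*(\delta^2)\,u(y,2r)$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof constants may depend on $N$. Translate $y_*$ to the origin. This multiplies $\delta^2$ by at most $CK^{d+1}$ and does not change the meaning of $O^*$. Now $\mu(B(y,1))\le2(1+|y|/K)^N$, so $u$ and $um$ are $O^*(1)$ for $r\ge1/4$. To prove (a) and (b) we may assume that $\delta$ is small, since otherwise any plane through $0$ works with $c=1$.

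(a) We have $u(y,r)\gtrsim r^{-n}$ for $|y|<1\le r$. So, by the definition of $\delta$, for each $s\ge1$ there is $(y_s,r_s)\in B(0,1)\times[s,2s]$ at which $(1+u)E\lesssim s^p\delta^2$. Let $L_s$ be a minimizing plane for $b(y_s,r_s)$ and $\Pi_s$ the projection onto its direction. Set $L=L_1$ and $\Pi=\Pi_1$. The plane $L$ contains $z_1=\Ex_{y_1,r_1}z$, and $|z_1|\lesssim1$. Since $G(y_1,r_1)$ is small, $A(y_1,r_1)\ge\Pi/2$.

For $s\ge4$, the Gaussian weight at $(y_s,r_s)$ dominates, up to a constant, both $\one_{B(0,s)}$ and the weight at $(y_1,r_1)$. Therefore
\[
\int_{B(0,s)}\dist(z,L_s)^2\,d\mu+\Ex_{y_1,r_1}\dist(z,L_s)^2\lesssim s^p\delta^2.
\]
The second term is at least $\dist(z_1,L_s)^2+\frac12|\Pi_s^\perp\Pi|^2$. It follows that $\dist(z,L)\le\dist(z,L_s)+Cs^p\delta$ in $B(0,s)$, and this gives (a).

(b) After a bounded rigid motion, $L=\R^n\times\{0\}$. Let $A'$ and $A''$ be the diagonal blocks of $A$. By (a), for $r\geq1/4$,
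\begin{equation}\label{eqA''}
u\tr A''=O^*(\delta^2),\qquad\text{while}\qquad|\Pi^\perp A|^2\le m\tr A''.
\end{equation}
If $\widetilde\Pi$ is a projection with $|A-\widetilde\Pi|^2=G$, then
\[
|A-\Pi|^2\lesssim G+|\Pi^\perp\widetilde\Pi|^2\lesssim G+m\tr A''.
\]
Since $|V'|\le|AV|+|A-\Pi||V|$ and $|AV|^2\le mA(V,V)$, we get $|V'|^2\lesssim mE+m^2\tr A''$. Thus
\[
|\nabla'(u^2)|^2\lesssim u^4|V'|^2=O^*(u^3E+\delta^2).
\]
By Fubini there are $r_*\in[1/4,1/2]$ and $v\in\R^k$ with $|v|<1$ such that
\[
\int_{\R^n}(1+|y'|)^{-d-1}\,u^3E((y',v),r_*)\,dy'\lesssim\delta^2.
\]
Write $f=u(\cdot,r_*)$, and let $c_1^2\approx1$ be the mean of $f(\cdot,v)^2$ on the unit ball of $\R^n$. By the Poincar\'e inequality and $|f-c_1|\le|f^2-c_1^2|/c_1$, the norm of $f(\cdot,v)-c_1$ in $L^2(B(y',1))$ is $O^*(\delta)$.

For the normal direction we use that $|e^{-s}-e^{-t}|\le|s-t|(e^{-s}+e^{-t})$. With Cauchy--Schwarz and (a), this yields
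\[
\big|f(y)-e^{-|y''|^2/2r_*^2}f(y',0)\big|\lesssim|y''|\int|z''|\big(e^{-|z-y|^2/2r_*^2}+e^{-|z-(y',0)|^2/2r_*^2}\big)d\mu(z)=O^*(\delta).
\]
So $\|f-u_\nu(\cdot,r_*)\|_{L^2(B(y,1))}=O^*(\delta)$, where $c=c_1e^{|v|^2/2r_*^2}$. Now (b) follows from \eqref{eqsemi}.

(c) In the same coordinates $\nabla'u_\nu=0$. By (b), $uV'=r\nabla'u=O^*(\delta)$ and
\[
u(A'-I)=r^2\nabla'^2u-uV'\otimes V'=O^*(\delta)\,m^{1/2}.
\]
Also $b\le\tr A''$, $G\le|A'-I|^2+2m\tr A''$, and $A(V,V)\le2m|V'|^2+2m\tr A''$. With \eqref{eqA''} we get $u^3E=O^*(\delta^2)\,um$, and we conclude by \eqref{eqtriv}.
\end{proof}

From now on $p$ is the exponent given by Lemma \ref{lemlin}, and $N=p+1$. By \eqref{eqnorm}, $u(y,2)\lesssim K^{-N}(1+|y|)^N$. So (c) and \eqref{eqtriv} give
\begin{equation}\label{eqK}
[E]_1\lesssim_\phi\min(1,\delta^2/K).
\end{equation}

\subsection{Blow-up limits}

\begin{lemma}\label{lemblow}
Fix $\phi$ and $c_0>0$. Let $\mu_j$ be normalized measures with $[E]_1\ge c_0\delta_j^2>0$. Then $K_j$ and $\delta_j$ are bounded, and along a subsequence one of the following holds.

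\textup{(I)} $\inf\delta_j>0$. The $\mu_j$ converge weakly to some $\mu_\infty\ne0$ with polynomial growth, $u_j\to u_{\mu_\infty}$ locally uniformly, and $[E]_1$, $[b]_1$ converge to their values for $\mu_\infty$.

\textup{(II)} $\delta_j\to0$. After multiplying $\mu_j$ by constants $\approx1$ and changing coordinates by bounded rigid motions, the flat measure of Lemma \ref{lemlin} is $\nu=\HH^n|_{\R^n}$, and the center of $\phi$ converges. There exist $h\in L^2_{loc}(\R^n;\R^k)$, a measure $\rho$ on $\R^d$ with values in the positive semidefinite $k\times k$ matrices, and a function $w(\cdot,r)=P_{r^2-1}w(\cdot,1)$ on $\R^n$, all with polynomial growth, such that
\begin{gather}
\mu_j\rightharpoonup\nu,\qquad\delta_j^{-1}z''\mu_j\rightharpoonup h\,\nu,\qquad\delta_j^{-2}z''\otimes z''\mu_j\rightharpoonup h\otimes h\,\nu+\rho,\label{eqweak}\\
\delta_j^{-1}(u_j-u_\nu)\to u_\nu\,\big(w(y',r)+r^{-2}y''\cdot H(y',r)\big),\qquad H(\cdot,r)=P_{r^2}h,\label{eqW}
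\end{gather}
locally uniformly for $r\ge1$. Define
\[
T=r^2\nabla^2w+y''\cdot\nabla^2H,\quad S_0=\frac{P_{r^2}(h\otimes h)-H\otimes H}{r^2}-\nabla H\,\nabla H^{\top},\quad S=S_0+\frac{u_\rho}{r^2u_\nu}.
\]
Then, after division by $\delta_j^2$,
\begin{equation}\label{eqlim}
b\to\tr S,\qquad G\to|T|^2,\qquad\tau^2\to(\tr T)^2,\qquad A(V,V)\to r^2|\nabla w|^2+r^{-2}S(y'',y''),
\end{equation}
and the brackets $[\,\cdot\,]_r$ of these quantities converge to the brackets of the limits, taken with weight $u_\nu^3$.
\end{lemma}

\begin{proof}
The bounds on $K_j$ and $\delta_j$ follow from \eqref{eqK}. So the $\mu_j$ have uniform polynomial growth and mass at least $1$ in a fixed ball, and (I) follows from \eqref{eqtriv} and dominated convergence.

Suppose that $\delta_j\to0$. By Lemma \ref{lemlin}(b), $\mu_j\rightharpoonup\nu$. By (a), the positive semidefinite matrix measures $(1,\zeta)\otimes(1,\zeta)\,\mu_j$, with $\zeta=z''/\delta_j$, have uniform polynomial growth. Any weak limit is positive semidefinite, which gives \eqref{eqweak}. By (b) and \eqref{eqsemi}, a subsequence of $\delta_j^{-1}(u_j-u_\nu)$ converges with all its derivatives to a function $W$ that satisfies \eqref{eqsemi}. Since $r^2\nabla''u+y''u=u\,\Ex z''$, in the limit $r^2\nabla''W+y''W=u_\nu H$. This gives \eqref{eqW} with $w=W|_{\{y''=0\}}$, and then \eqref{eqsemi} gives the formula for $w$.

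Consequently $\log u_j=-|y''|^2/2r^2+\delta_j(w+r^{-2}y''\cdot H)+o(\delta_j)$ in $C^2_{loc}$. Computing the block $A''$ from \eqref{eqweak}, and the rest from this expansion, we find
\[
V=\begin{pmatrix}\delta_j(r\nabla w+r^{-1}\nabla H^{\top}y'')+o(\delta_j)\\-y''/r+o(1)\end{pmatrix},\quad
A=\begin{pmatrix}I+\delta_jT+o(\delta_j)&\delta_j\nabla H^{\top}+o(\delta_j)\\\delta_j\nabla H+o(\delta_j)&\delta_j^2(S+\nabla H\nabla H^{\top})+o(\delta_j^2)\end{pmatrix}.
\]
The $n$ largest eigenvalues of $A$ are those of $I+\delta_jT$, up to $o(\delta_j)$. By taking the Schur complement, the others are those of $\delta_j^2S$, up to $o(\delta_j^2)$. This proves the first three limits in \eqref{eqlim}, and the fourth follows by direct multiplication. The brackets converge by (c) and dominated convergence.
\end{proof}

The matrix $r^2S_0$ is the covariance of the part of degree at least $2$ in the Hermite expansion of $h$ around $y'$. By Bessel's inequality,
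\begin{equation}\label{eqbessel}
S_0\ge0,\qquad\tr S_0\ge\tfrac12\,r^2|\nabla^2H|^2.
\end{equation}

\section{The difficult inequality}\label{secdiff}

\subsection{Non-flat uniform measures}
For $n\ge3$ there are non-flat measures with $\Delta_\mu=0$ on the support. The next weight detects them at a bounded total cost.

\begin{lemma}\label{lemnon}
To each measure $\mu$ one can associate a Borel function $\fn\ge0$ on $\R^d\times(0,\infty)$, in a way which is invariant under translations, dilations, and multiplication by constants, so that:
\begin{itemize}
\item[(a)] $\int_{\{r\ge r_0\}}\fn\,d\sfb\lesssim\sfb(\{r\ge r_0\})$ for all $r_0>0$;
\item[(b)] if $\mu_j\rightharpoonup\nu$ and $\nu$ is uniform and not flat, then $\KK(\fn_j\sfb_j)\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
For $i\ge1$ and $t>0$, let $R_i=\exp(2^i)$, and let $\NN_i(t)$ be the set of $x\in\R^d$ such that
\begin{equation}\label{eqNi}
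\sfb\big(B(x,2t)\times[R_i^{-2}t,t]\big)\le i\,\beta^2\theta(x,t)\,\mu(B(x,t)).
\end{equation}
Define
\[
\fn(x,r)=\sum_{i\ge1}2^{-i}\int_{R_ir}^{R_i^2r}\one_{\NN_i(t)}(x)\,\frac{dt}t.
\]
Sum \eqref{eqNi} over a maximal $2t$-separated subset of $\NN_i(t)$. Since $\beta^2\theta(x,t)\lesssim\beta^2\theta(z,2t)$ for $z\in B(x,t)$, we get
\[
\sfb\big(\NN_i(t)\times[R_i^{-2}t,t]\big)\lesssim i\int\beta^2\theta(z,2t)\,d\mu(z).
\]
Then (a) follows by Fubini, because $\sum i2^{-i}<\infty$.

For (b), let $x_j\to x\in\supp\nu$ and $r_j\to r>0$. Spheres centered at $x$ are $\nu$-null, so $\beta_j(x_j,r_j)\to\beta_\nu(x,r)$, and likewise for $\theta$. These functions are locally uniformly bounded, and thus $\sfb_j\rightharpoonup\sfb_\nu$. For $\nu$, the left-hand side of \eqref{eqNi} is at most $C_\nu t^n$ by (U2). By (U3), the right-hand side is at least $c_\nu\,i\,t^n$ for $t$ large. So, for every large $i$ and every $t\in(R_ir,R_i^2r)$, the inequality \eqref{eqNi} holds for $\mu_j$ at $x_j$ when $j$ is large. By Fatou's lemma the $i$-th term of $\fn_j(x_j,r_j)$ tends to $1$, whence $\fn_j(x_j,r_j)\to\infty$. Since $\sfb_\nu(\{r>1\})>0$ and $\sfb_j\rightharpoonup\sfb_\nu$, this implies (b).
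\end{proof}

\subsection{The Main Lemma}

\begin{lemma}[\bf Main Lemma]\label{mainlemma}
For every $\epsilon\in(0,1)$ there exist $R\ge2$ and $C_\epsilon$ such that, if $\phi$ is the weight with $\eta=R^{-2}$, every finite measure $\mu\neq0$ satisfies
\begin{equation}\label{eqML}
[\Psi]_1\le\tfrac72[b]_1+\tfrac13[b]_2+\epsilon\big([E]_R+\KK\se+\KK(\fn\sfb)\big)+C_\epsilon\,\KK\sd.
\end{equation}
\end{lemma}

Let us deduce the first inequality in \eqref{eqmain}. Integrate \eqref{eqML} over $r\ge r_0$. By \eqref{eqint}, Lemma \ref{lemnon}(a), \eqref{eqbetab}, and \eqref{eqeX}, the terms multiplied by $\epsilon$ contribute at most $C\epsilon(X+Y)$, with $C$ independent of $\epsilon$. Using the identity \eqref{eqid} on the left-hand side, we get at $r=r_0$
\[
4X+Y-\tfrac14rY'\le\big(\tfrac72+\tfrac13\big)X+C\epsilon(X+Y)+C'_\epsilon\|\sd\|.
\]
Fix $\epsilon$ so that $C\epsilon\le1/12$. As $X(r)$ is finite,
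\[
\tfrac1{12}X(r)+\tfrac12Y(r)-\tfrac14rY'(r)\le C\|\sd\|\quad\text{for all }r>0.
\]
In particular $-(r^{-2}Y)'\le4C\|\sd\|r^{-3}$. Integrating from $r$ to $\infty$ gives $Y^*\lesssim\|\sd\|$. Since $|rY'|\lesssim Y$, also $X(r)\lesssim\|\sd\|$ for all $r$. By Lemma \ref{lemmax}, \eqref{eqY}, and \eqref{eqbetab},
\[
\int U_\mu^2\,d\mu\lesssim\JJ(\mu)+Y^*\lesssim\|\sd\|\lesssim\DD(\mu).
\]

\section{Proof of the Main Lemma}\label{secML}

\subsection{Reduction to a linear inequality}
Let $R$ be given by Lemma \ref{lemlinear} below. Suppose that \eqref{eqML} fails, with $C_\epsilon=j$, for normalized measures $\mu_j$. Then $[E]_1>\epsilon\delta_j^2$, so $\delta_j>0$ by \eqref{eqK}, and Lemma \ref{lemblow} applies. By \eqref{eqK} again,
\begin{equation}\label{eqfail}
\KK\sd_j=o(\delta_j^2),\qquad\sup_j\KK(\fn_j\sfb_j)<\infty.
\end{equation}

In case (I), $\mu_\infty$ satisfies $[E]_1>0$, and so it is not flat. By \eqref{eqfail}, its function $D$ vanishes on $\supp\mu_\infty\times[1,\infty)$. By \eqref{eqD}, the uniqueness theorem for the Laplace transform, and left continuity in $r$, we have $\Delta_{\mu_\infty}=0$ on $\supp\mu_\infty\times(0,\infty)$. Hence $\mu_\infty$ is uniform by Lemma \ref{lemunif}, and Lemma \ref{lemnon}(b) contradicts \eqref{eqfail}.

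In case (II), we have $|D_\nu(x,r)|\lesssim|x''|^2$ for $r\ge1$. By Lemma \ref{lemlin}(a) and \eqref{eqfail}, the $L^1(d\mu_j\,dr)$ norm of $\delta_j^{-1}(D_j-D_\nu)$ on compact subsets of $\{r\geq1\}$ tends to $0$. Then \eqref{eqW} and $\mu_j\rightharpoonup\nu$ give
\begin{equation}\label{eqw}
w(\cdot,r)=w(\cdot,2r)\quad\text{for all }r\ge1.
\end{equation}
Divide the negation of \eqref{eqML} by $\delta_j^2$ and let $j\to\infty$. Denoting the limits in \eqref{eqlim} by the same letters, we obtain
\[
[\Psi]_1\ge\tfrac72[b]_1+\tfrac13[b]_2+\epsilon[E]_R+\epsilon.
\]
This contradicts the next lemma, and so the Main Lemma follows from it.

\subsection{The linear inequality}

\begin{lemma}\label{lemlinear}
Let $R$ be a large enough power of $2$, depending only on $\epsilon$ and $d$. Let $\phi$ be any translate of the weight with $\eta=R^{-2}$. If $h$, $\rho$, $w$ are as in Lemma \ref{lemblow}\textup{(II)} and \eqref{eqw} holds, then the limits in \eqref{eqlim} satisfy
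\[
[\Psi]_1\le\tfrac72[b]_1+\tfrac13[b]_2+\epsilon[E]_R.
\]
\end{lemma}

\begin{proof}
If $y$ is a Gaussian vector with mean $y_0$ and covariance at most $R^2I$, and $q\ge0$ is a polynomial of degree at most $2$, then
\begin{equation}\label{eqgauss}
\Ex[\phi(y)q(y)]=(1+O(R^{-1}))\,\phi(y_0)\,\Ex\,q(y).
\end{equation}
This follows from $|\nabla\log\phi|\le R^{-2}$, Cauchy--Schwarz, and $\Ex\,q^2\lesssim(\Ex\,q)^2$. Each quantity in \eqref{eqlim} is the sum of a non-negative term that depends on $(h,w)$ and a non-negative term that is linear in $\rho$. We treat the two separately. Let $c_k=(2\pi/3)^{k/2}$.

\emph{The contribution of $\rho$.} By linearity we may suppose that $\rho$ is a point mass at $z$, with a positive semidefinite matrix $S_1$ of trace $1$. Put $x=|z''|^2/3$. We have
\[
|y''|^2+\tfrac12|y''-z''|^2=\tfrac32|y''-z''/3|^2+x.
\]
So $r^{-k}u_\nu^3S\,dy$ equals $c_kr^{-2}e^{-x/r^2}S_1$ times the Gaussian law with mean $y_0=(z',z''/3)$ and covariance $r^2I_n\oplus\frac{r^2}3I_k$. For $r=1$, this law gives $3\,\Ex\,S_1(y'',y'')\le1+x$. Apply \eqref{eqgauss}. In units of $c_k\phi(y_0)$, and up to factors $1+O(R^{-1})$,
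\[
[b]_1=e^{-x},\qquad[b]_2=\tfrac14e^{-x/4},\qquad[\Psi]_1\le(1+x)e^{-x}.
\]
Thus it suffices to check that
\[
\inf_{x\ge0}\frac{\frac72+\frac1{12}e^{3x/4}}{1+x}>1.
\]
The quotient tends to $\infty$ with $x$. The difference between numerator and denominator is smallest when $e^{3x/4}=16$, where it equals $\frac{23}6-\frac43\log16>0.13$.

\emph{The contribution of $(h,w)$.} Now $\rho=0$. Let $\|\cdot\|$ be the norm in $L^2(\R^n,c_k\phi(y',0)\,dy')$. Write $H$, $w$, $S_0$ for the functions at $r=1$, and $H_R=H(\cdot,R)$. Put
\[
s=\|(\tr S_0)^{1/2}\|^2,\qquad e=[E]_R.
\]
The weight $r^{-k}u_\nu^3$ is $c_k$ times the centered Gaussian density in $y''$ with covariance $r^2I/3$. By \eqref{eqgauss}, up to factors $1+O(R^{-1})$ we have $[b]_1=s$ and
\begin{equation}\label{eqPsi}
[\Psi]_1=\tfrac23\|\nabla^2H\|^2+\tfrac13\|\Delta H\|^2+s+2\|\nabla^2w\|^2+\|\Delta w\|^2+3\|\nabla w\|^2.
\end{equation}
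By \eqref{eqbessel}, and since $w(\cdot,R)=w$ by \eqref{eqw},
\[
\|\nabla^2H\|^2\le2s,\qquad\|\nabla^2H_R\|^2+\|\nabla w\|^2\lesssim R^{-2}e.
\]
The weight varies slowly, so $\|P_tf\|+\sqrt t\,\|\nabla P_tf\|\lesssim\|f\|$ for $t\le R^2$. As $w=w(\cdot,2)=P_3w$, we get $\|\nabla^2w\|\lesssim\|\nabla w\|$. Hence the last three terms in \eqref{eqPsi} are $O(R^{-2}e)$.

It remains to estimate $\|\Delta H\|$. The function
\[
\widetilde H=H-H_R=-\frac12\int_0^{R^2-1}P_t\Delta H\,dt
\]
satisfies $\|\nabla\widetilde H\|\lesssim R\sqrt s$ and $\|\nabla^2\widetilde H\|\lesssim\sqrt s$. Integrating by parts,
\[
\|\Delta\widetilde H\|^2-\|\nabla^2\widetilde H\|^2\le CR^{-2}\|\nabla\widetilde H\|\,\|\nabla^2\widetilde H\|\le CR^{-1}s.
\]
With the bound for $\nabla^2H_R$, this gives $\|\Delta H\|^2\le2s+CR^{-1}(s+e)$. Altogether,
\[
[\Psi]_1\le\big(\tfrac43+\tfrac23+1\big)s+CR^{-1}(s+e)=3s+CR^{-1}(s+e),
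\]
which is at most $\frac72[b]_1+\epsilon e$ for $R$ large.
\end{proof}

\section{The converse inequality}\label{secconv}

In this section we prove that $\DD(\mu)\lesssim\JJ(\mu)+Y^*$. By \eqref{eqY}, this completes the proof of Theorem \ref{teomain}. We may assume that $\JJ(\mu)+Y^*<\infty$.

\subsection{Estimating the excess}

\begin{lemma}\label{leme}
We have $\|\se\|\lesssim\JJ(\mu)+Y^*$.
\end{lemma}

\begin{proof}
Take $\phi$ with $\eta=1$. We claim that for each $\epsilon>0$ there is $C_\epsilon$ such that
\[
[b]_1\le\epsilon\,\KK\se+C_\epsilon\,\KK\sfb
\]
for all finite measures. Integrating this and using \eqref{eqeX}, we get $X\le C\epsilon(X+Y)+C'_\epsilon\JJ(\mu)$ at every $r_0$. The lemma follows by fixing $\epsilon$ small and using \eqref{eqeX} again.

Suppose that the claim fails with $C_\epsilon=j$ for normalized measures $\mu_j$. Then Lemma \ref{lemblow} applies, and $\KK\sfb_j=o(\delta_j^2)$ by \eqref{eqK}. Fix $s$. For $x\in B(y_*,1)$ and $r$ in a fixed interval of large enough radii, $\beta_j(0,s)^2\lesssim_s\beta_j^2\theta_j(x,r)$. Hence $\beta_j(0,s)=o(\delta_j)$ for every $s$. In case (I) it follows that $\mu_\infty$ is supported in a plane. So $[b]_1\to0$, which contradicts $[b]_1>\epsilon\delta_j^2$.

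In case (II), for $s$ large the minimizing planes for $\beta_j(0,s)$ converge to $\R^n$. So they are graphs of affine maps $\delta_j\ell_j$, with
\[
\int_{B(0,s)}|\delta_j^{-1}z''-\ell_j(z')|^2\,d\mu_j\to0.
\]
By Lemma \ref{lemlin}(a) and $\mu_j\rightharpoonup\nu$, the $\ell_j$ are bounded. Thus $h$ is affine and $\rho=0$ in $B(0,s)$. As $s$ is arbitrary, $S=0$. Then $[b]_1=o(\delta_j^2)$, which is again a contradiction.
\end{proof}

\subsection{Transportation coefficients}
To pass from Gaussians to characteristic functions of balls we use the quadratic Wasserstein distance $W_2$. We need the following facts, for which see \cite{Vi}. The function $W_2^2$ is jointly convex, and it does not increase under convolution. For probability measures $\pi_1$, $\pi_2$, $f\gamma$, where $\gamma$ is Gaussian with covariance $tI$,
\begin{equation}\label{eqtal}
W_2^2(\pi_1,\pi_2)\le2\int|z|^2\,d|\pi_1-\pi_2|,\qquad W_2^2(f\gamma,\gamma)\le2t\int(f-1)^2\,d\gamma.
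\end{equation}
The second estimate follows from Talagrand's inequality.

Let $\alpha(y,r)$ be the $W_2$ distance from the law of $\xi$ under $\Ex_{y,r}$ to the family of Gaussian laws whose covariance is a projection. Put
\[
\fa(y,r)=u^3\alpha^2\,\one_{\{m\le n+2\}},\qquad\text{so that}\quad\fa\lesssim u^3.
\]

\begin{lemma}\label{lemalt}
Let $\mu$ be normalized and let $s\ge1$. Either $\mu(B(0,s))^3\lesssim_s\delta^2$, or $K\lesssim_s1$ and the plane of Lemma \ref{lemlin} satisfies $\dist(0,L)\le2s$.
\end{lemma}

\begin{proof}
By \eqref{eqnorm}, $\mu(B(0,s))\lesssim_sK^{-N}$. If $\dist(0,L)>2s$, then also $\mu(B(0,s))\lesssim_sK^p\delta^2$ by Lemma \ref{lemlin}(a), and the first alternative holds. If $\dist(0,L)\le2s$, then $u_\nu(0,1)\gtrsim_s1$, while $u(0,1)\lesssim K^{-N}$. For $K$ large, (b) then gives $K^p\delta\gtrsim_s1$, and the first alternative holds again.
\end{proof}

In the second alternative we use \emph{adapted coordinates}. That is, we divide $\mu$ by $c$ and move it rigidly so that $\nu=\HH^n|_{\R^n}$, and so that the former origin becomes a point $a=(0,a'')$ with $|a''|\le2s$. The constants in $O^*$ may then depend on $s$. Let $\pi_y$ be the law of $z$ under $\Ex_{y,1}$, and let $\gamma_{y'}$ be the standard Gaussian on $\R^n\times\{0\}$ centered at $(y',0)$. We claim that
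\begin{equation}\label{eqslab}
u(y,1)\,W_2^2(\pi_y,\gamma_{y'})\le C\,\fa(y,1)+O^*(\delta^2)\quad\text{if }|y''|\le1/2,
\end{equation}
with $C=C(d)$.

Indeed, the left-hand side is $O(um)=O^*(1)$. So we may assume that the errors in Lemma \ref{lemlin}(b), for $i\le2$, are small at $y$. Then $u\approx1$ and $V=(0,-y'')+O^*(\delta)$. Also $m\le n+2$, because for $\nu$ we have $m=1+n+|y''|^2$. Let $v$ and $\widetilde\Pi$ be the mean and covariance of an optimal Gaussian for $\alpha(y,1)$, and let $\Pi$ be the projection onto $\R^n$. Means and standard deviations are $1$-Lipschitz for $W_2$. Hence $|v-V|\le\alpha$ and, by \eqref{eqA''},
\[
|\Pi^\perp\widetilde\Pi|\le\alpha+(\tr A'')^{1/2}=\alpha+O^*(\delta).
\]
The triangle inequality gives $W_2(\pi_y,\gamma_{y'})\le C\alpha+O^*(\delta)$, which proves \eqref{eqslab}.

\begin{lemma}\label{lema}
We have $\int\fa\,d\sigma\lesssim\|\se\|+Y^*$.
\end{lemma}

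\begin{proof}
We will show that, for $R\ge8(n+1)$,
\begin{equation}\label{eqrec}
\fa(0,R)\le C_R\,\KK\se+CR^{-n-2}\int e^{-|y|^2/2R^2}\,\fa(y,1)\,dy,
\end{equation}
with $C=C(d)$. Integrating this over $r\ge r_0$ and dividing by $R^k$, we get
\[
\int_{\{r\ge Rr_0\}}\fa\,d\sigma\le C_R\|\se\|+CR^{-2}\int_{\{r\ge r_0\}}\fa\,d\sigma.
\]
By \eqref{eqY} these integrals are finite, and the range $r_0\le r\le Rr_0$ contributes at most $C_RY^*$. The lemma follows by fixing $R$ large and letting $r_0\to0$.

To prove \eqref{eqrec}, we may assume that $\mu$ is normalized and that $m(0,R)\le n+2$. By Chebyshev's inequality, $u(0,R)\lesssim\mu(B(0,s))$ with $s=(n+1)R$. So only the second alternative of Lemma \ref{lemalt} has to be considered, and we use adapted coordinates. Since $\fa(a,R)\lesssim_R1$, we may also assume that $\delta$ is small in terms of $R$. Then $u(a,R)\approx1$.

Consider the measure
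\[
d\omega(y)=e^{-|y'|^2/2(R^2-1)}\,e^{|y''|^2/2}\,\one_{\{|y''-a''/R^2|<1/4\}}\,dy,
\]
which is supported in $\{|y''|\le1/2\}$. A direct computation gives
\[
\int e^{-|z-y|^2/2}\,d\omega(y)=c'\,e^{-|z-a|^2/2R^2}\,\Phi(z''),\qquad
\Phi(z'')=c''e^{-(1-R^{-2})|z''|^2/2}\int_{|v|<1/4}e^{z''\cdot v}\,dv,
\]
where $c''$ is chosen so that $\Phi(0)=1$. As $\Phi$ is smooth, even, and bounded, $|\Phi-1|\lesssim|z''|^2$. Let $\widetilde\omega$ be the probability measure proportional to $u(\cdot,1)\,\omega$, and note that $\int u(\cdot,1)\,d\omega\approx R^n$. We compare in three steps the law $\pi$ of $z$ under $\Ex_{a,R}$ with the centered Gaussian $\Gamma$ on $\R^n$ of covariance $R^2I_n$.

First, the mixture $\pi_1=\int\pi_y\,d\widetilde\omega(y)$ is proportional to $\Phi\,\pi$. By \eqref{eqtal} and Lemma \ref{lemlin}(a), $W_2^2(\pi,\pi_1)\lesssim_R\delta^2$.

Second, let $\pi_2=\int\gamma_{y'}\,d\widetilde\omega(y)$. By convexity and \eqref{eqslab},
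\[
W_2^2(\pi_1,\pi_2)\le CR^{-n}\int e^{-|y-a|^2/2R^2}\,\fa(y,1)\,dy+C_R\delta^2.
\]

Third, by Lemma \ref{lemlin}(b), the law of $y'$ under $\widetilde\omega$ has density $1+O^*(\delta)$ with respect to the Gaussian of covariance $(R^2-1)I_n$. Applying \eqref{eqtal} and convolving with $\gamma_0$, we get $W_2^2(\pi_2,\Gamma)\lesssim_R\delta^2$.

Since $\alpha(a,R)\le R^{-1}W_2(\pi,\Gamma)$, these three estimates yield \eqref{eqrec}.
\end{proof}

\subsection{Estimating \texorpdfstring{$\Delta_\mu$}{the density coefficients}}

\begin{lemma}\label{lemDelta}
For every finite measure $\mu\neq0$,
\[
\int_{B(0,1)}\int_1^2\Delta_\mu(x,r)^2\,\frac{dr}r\,d\mu(x)\lesssim\KK\se+\int_{B(0,11)}\fa(y,1)\,dy.
\]
\end{lemma}

\begin{proof}
Let $\mu$ be normalized. The left-hand side is $O(\mu(B(0,5))^3)$. So we may assume that $\delta$ is small and that the second alternative of Lemma \ref{lemalt} holds with $s=5$. We use adapted coordinates, and we denote the right-hand side by $\lambda^2$. By \eqref{eqslab} there is $y\in B(0,1/2)$ with $W_2(\pi_y,\gamma_{y'})\lesssim\lambda$. Let $(z,\tilde z)$ be an optimal coupling of these two laws.

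Let $f$ be a bounded Lipschitz function equal to $(2\pi)^{n/2}e^{|\cdot-y|^2/2}$ on $B(0,20)$, and let $\omega_n$ be the volume of the unit ball of $\R^n$. For $x\in B(a,1)$, put $Z_0=|\tilde z-(x',0)|$ and $Z=|z-\tilde z|+|x''|$. For $1\le r\le4$,
\[
\mu(B(x,r))=u(y,1)\,\Ex\big[f(z)\one_{\{|z-x|<r\}}\big],\qquad\omega_nr^n=u_\nu(y,1)\,\Ex\big[f(\tilde z)\one_{\{Z_0<r\}}\big].
\]
Since $\big||z-x|-Z_0\big|\le Z$, it follows that
\[
|\mu(B(x,r))-\omega_nr^n|\lesssim\lambda+\mathbb P(|Z_0-r|\le Z).
\]
The variable $Z_0$ has a bounded density. So, if $\mathcal M$ is the Hardy--Littlewood maximal operator, for $0\le\psi\in L^2(\R)$ we have
\[
\int\psi(r)\,\mathbb P(|Z_0-r|\le Z)\,dr\le2\,\Ex\big[Z\,\mathcal M\psi(Z_0)\big]\lesssim(\Ex Z^2)^{1/2}\|\psi\|_2.
\]
By duality, $\int_1^4|\theta_\mu(x,r)-\omega_n|^2\,dr\lesssim\lambda^2+|x''|^2$. We conclude by integrating in $x$ and using Lemma \ref{lemlin}(a).
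\end{proof}

Integrating Lemma \ref{lemDelta} over all $r>0$, and applying Lemmas \ref{lema} and \ref{leme}, we obtain
\[
\DD(\mu)\lesssim\|\se\|+\int\fa\,d\sigma\lesssim\JJ(\mu)+Y^*.
\]
Theorem \ref{teomain} is proved.

\section{Singular integrals and removable sets}\label{secapp}

\begin{proof}[Proof of Theorem \ref{teosio}]
Assume (a). For a cube $Q$ of side $\ell$, we have $M_{\mu|_Q}\gtrsim\mu(Q)/\ell^n$ on $Q$. So Theorem \ref{teomain} implies that $\mu$ has $n$-growth and that $\JJ(\mu|_Q)\le C\mu(Q)$. By Theorem C(i), every odd singular integral satisfies
\[
\sup_t\int_Q|T_t(\mu|_Q)|^2\,d\mu\le C\mu(Q)\quad\text{for all cubes }Q.
\]
For an antisymmetric kernel and a measure with $n$-growth, this condition implies $L^2(\mu)$ boundedness, by the non-homogeneous $T1$ theorem \cite{NTV}. This proves (b).

Conversely, assume (b), or assume that $d=n+1$ and the Riesz transform is bounded. By parts (ii) and (iii) of Theorem C, $\int U_{\mu|_Q}^2\,d\mu|_Q\le C\mu(Q)$ for all cubes $Q$. Then (a) follows from Theorem \ref{teomain}.
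\end{proof}

\begin{proof}[Proof of Corollary \ref{corocap}]
If $\mu\neq0$ is supported on $\Sigma$ and $U_\mu\le1$ on $\supp\mu$, Theorem \ref{teomain} gives $\DD(\mu/\|\mu\|)\lesssim\|\mu\|^{-2}$. By Theorem C(iii), this proves the upper bound for $\kappa(\Sigma)$.

Now let $\mu$ be a probability measure on $\Sigma$ with $\DD(\mu)<\infty$. By Theorem \ref{teomain} and Chebyshev's inequality, there is a compact set $F\subset\Sigma$ with $\mu(F)\ge1/2$ on which $U_\mu\le\lambda:=C\,\DD(\mu)^{1/2}$. The potential $U_\mu$ is monotone and homogeneous of degree $1$ in $\mu$. So $\nu=\lambda^{-1}\mu|_F$ satisfies $U_\nu\le1$ on $\supp\nu$, and Theorem C(iii) gives $\kappa(\Sigma)\gtrsim\DD(\mu)^{-1/2}$.
\end{proof}

\end{document}
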